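\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{{\cal O}}
\newcommand{\Ot}{\widetilde{\cal O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\T}{^{\mathsf T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\pb}[3]{\begin{center}\fbox{\begin{minipage}{.93\linewidth}
\begin{problem}[\textsc{#1}]\
\begin{description}\item[Input:] #2 \item[Output:] #3\end{description}
\end{problem}\end{minipage}}\end{center}}

\begin{document}

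\title{Fully polynomial FPT algorithms for all graphs of bounded clique-width, with no decomposition given}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A parameterized algorithm for a problem in P is \emph{fully polynomial} if its running time is polynomial in the parameter and nearly linear in the size of the input.
For treewidth, such algorithms can start from the bare graph, because a tree decomposition of width $\Oh(k^2)$ can itself be found in fully polynomial time (Fomin et al., SODA 2017).
Coudert, Ducoffe and Popa (SODA 2018) carried this program over to clique-width, but they had to assume that a decomposition is supplied, or else restrict the input to subclasses.

We remove this assumption.
For a graph of rank-width $k$, and hence for a graph of clique-width $k$, we compute a rank decomposition of width $\Oh(k^2)$ in randomized time $\Ot(k^4\cdot(n+m))$.
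We also compute one of width $5k$ in time $\Ot(2^{\Oh(k)}\cdot n+m)$, where the best published single-exponential bound was $\Oh(8^k\cdot n^4)$.
Both results hold for symmetric matrices over every finite field.
From the bare input, we then count triangles and compute the girth in $\Ot(k^4\cdot(n+m))$-time for clique-width $k$, and we count any fixed subgraph and build an exact distance oracle in fully polynomial time.
We also compute ranks and determinants and solve linear systems in $\Ot(k^4\cdot(n+m))$-time for matrices of rank-width $k$ with $m$ nonzero entries.

Our algorithms read cuts off the inverse of the adjacency matrix with a random diagonal.
This inverse is dense, but the cuts found in it suffice to compress it, and a recursion on the edges keeps it compressed throughout.
\end{abstract}

\section{Introduction}

Many basic problems are solvable in polynomial time and yet have no known algorithm close to linear time.
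Examples are counting triangles, computing the girth, preparing a graph for fast distance queries, and solving a sparse linear system over a finite field.
One way forward is to measure the structure of the input by a parameter $k$ and to look for a running time of $k^{\Oh(1)}\cdot(n+m)$, up to logarithmic factors~\cite{GMN17,FLPSW18}.
Such \emph{fully polynomial FPT} algorithms beat the general-purpose ones even when $k$ is a small power of $n$.

For dense graphs, the standard parameter is \emph{clique-width}~\cite{CMR00}.
Coudert, Ducoffe and Popa~\cite{CDP19} began its study in this setting.
They solved \textsc{Triangle Counting} and \textsc{Girth} in $\Oh(k^2\cdot(n+m))$-time when a $k$-expression is part of the input, and they identified the need for that expression as the bottleneck.
This is one reason why their other algorithms use larger parameters, such as modular-width and split-width, whose decompositions are easy to compute.
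The question left behind is whether small clique-width can be exploited in fully polynomial time when only the graph is given.
We show that it can, and that the same holds for the smaller parameter rank-width.

\paragraph{Related work: Computing decompositions.}
For treewidth, Fomin et al.~\cite{FLPSW18} compute a decomposition of width $\Oh(k^2)$ in $\Oh(k^7\cdot n\log n)$-time.
This is what frees their algorithms for matchings, flows and linear algebra from a given decomposition.

For clique-width, the known route goes through rank-width, introduced by Oum and Seymour~\cite{OS06}.
Oum~\cite{Oum08} finds a rank decomposition of width $3k+1$ in $\Oh(8^k\cdot n^4)$-time.
Fomin and Korhonen~\cite{FK22} obtain width $2k$ in $2^{2^{\Oh(k)}}\cdot n^2$-time.
Korhonen and Soko{\l}owski~\cite{KS24} obtain width $k$ in time $f(k)\cdot n^{1+o(1)}+\Oh(m)$.
Every algorithm surveyed in~\cite{KS24} that improves on $n^4$ has an at least doubly exponential dependency on $k$.
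For fixed width, branch decompositions of represented matroids can be found in matrix multiplication time~\cite{CKO26}.
None of these can serve as the first step of a fully polynomial algorithm.

\paragraph{Related work: Algorithms that avoid a decomposition.}
Bonnet et al.~\cite{BDPST26} detect triangles in expected linear time, and $K_4$ and $K_5$ in nearly linear time, in every class of linear neighbourhood complexity.
This covers each fixed clique-width.
However, their bounds depend on the neighbourhood complexity, which can be exponential in the clique-width.
Indeed, a bipartite graph in which $2^k$ vertices realize all the neighbourhoods on $k$ others has clique-width at most $k+2$.

Two groups of problems from~\cite{CDP19} are outside our scope.
For \textsc{Maximum Matching}, an almost-linear algorithm on all graphs has been announced~\cite{OAI26}.
For \textsc{Diameter}, \textsc{Hyperbolicity} and \textsc{Betweenness Centrality}, a fully polynomial algorithm would refute the Strong Exponential Time Hypothesis~\cite{AVW16,CDP19}.

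\subsection{Our results}

Our main result, Theorem~\ref{thm:main}, computes a rank decomposition of width $\Oh(k^2)$ in $\Ot(k^4\cdot(n+m))$-time.
To our knowledge it is the first decomposition algorithm for clique-width or rank-width that is both polynomial in $k$ and nearly linear in the input.
It also gives a constant-factor approximation that is both single-exponential in $k$ and nearly linear.

Table~\ref{tab:summary} lists the consequences.
There $rw_\F$ is the rank-width over any finite field $\F$, and $rw_\Q$ is the rank-width over the rationals.
Both are at most the clique-width, and at most the treewidth plus one.
Neither a decomposition nor the value of $k$ is part of the input.
All the algorithms are randomized and correct with high probability.

\begin{table}[htb]
\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & $k$ & Time\\
\hline
Rank decomposition of width $\Oh(k^2)$ & $rw_\F$ & $\Ot(k^4\cdot(n+m))$\\
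Rank decomposition of width $5k$ & $rw_\F$ & $\Ot(2^{\Oh(k)}\cdot n+m)$\\
\hline
\textsc{Triangle Counting}, \textsc{Girth} & $rw_\Q$ & $\Ot(k^4\cdot(n+m))$\\
\textsc{$H$-Counting}, for any fixed $H$ & $rw_\Q$ & $\Ot(k^{\Oh(1)}\cdot n+k^4\cdot m)$\\
\textsc{Distance Oracle} & $rw_\F$ & $\Ot(k^6\cdot(n+m))$, queries in $\Ot(k^6)$\\
\hline
Rank, determinant, linear systems & $rw_\F$ & $\Ot(k^4\cdot(n+m))$\\
\hline
\end{tabular}
\caption{Running times from the bare input.}
\label{tab:summary}
\end{table}

We do not produce a clique-width expression with $k^{\Oh(1)}$ labels.
The applications work directly on the rank decomposition, so they never pay the exponential cost of converting it.

\subsubsection*{Highlight of our decomposition algorithm}

Let $A$ be the adjacency matrix, let $D$ be a diagonal matrix of indeterminates, and let $M=(A+D)^{-1}$.
Every cut has the same rank in $M$ as in $A$, but cuts of low rank are much easier to find in $M$.
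We pick $\Oh(k^2)$ random rows of $M$.
For every other row, we record the length of its longest prefix that is spanned by the corresponding prefixes of the chosen rows.
Then we cut at the median length.
The cut always has rank $\Oh(k^2)$, and it is balanced with constant probability.

This needs only $\Ot(k^2)$ products of $M$ with vectors.
By recursing on both sides, we turn any procedure for such products into a representation of $M$ of size $\Ot(k^2\cdot n)$.
The difficulty is that a product with $M$ amounts to solving a linear system in $A+D$, for which we would want the decomposition first.
We break the circle by inserting the edges by divide and conquer.
A batch of edges is processed on the submatrix of the inverse indexed by its endpoints.
An update formula then provides products with the new inverse on a larger index set, and we compress that matrix afresh.

\smallskip
Several ingredients are borrowed.
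The link between generic matrices and connectivity is classical~\cite{Mur00,CLL13}.
Svitkina and Fleischer~\cite{SF11} used the square-root fluctuations of a random sample to find sparse cuts of submodular functions in polynomial time.
The same phenomenon explains our width $k^2$, and our contribution lies in the running time rather than in this ratio.
Our representations are hierarchical matrices~\cite{Hac99}, and Lin, Lu and Ying~\cite{LLY11} recover these level by level from products when the tree is known.
Recursive updates of submatrices of an inverse appear in Harvey's matching algorithm~\cite{Har09}.
The final control of the width follows~\cite{OS06}, with balancing steps interleaved as is usual for treewidth~\cite{FLPSW18}.
What is new is that the tree itself can be learned from few products, and that this makes the whole recursion nearly linear.

\subsection{Organization of the paper}

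Section~\ref{sec:prelim} fixes the notation and two routines of linear algebra.
Section~\ref{sec:cuts} shows how to find balanced cuts in the inverse.
Section~\ref{sec:main} computes the inverse and proves the main result.
Section~\ref{sec:graphs} treats cycle and distance problems, and Section~\ref{sec:matrices} treats matrices.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and matrices are given as lists of their nonzero entries.
Throughout, $V$ is a linearly ordered set of $n\ge2$ vertices.
We write $B[X,Y]$ for the submatrix of $B$ with rows $X$ and columns $Y$, and $B[X]$ for $B[X,X]$.
The notation $\Ot$ hides a power of $\log n$ that does not depend on $k$.
\emph{With high probability} means with probability at least $1-n^{-c}$, for any prescribed constant $c$.

We compute in a finite field $\F$, at unit cost per operation.
We assume that $|\F|\ge n^{c'}$ for a large enough constant $c'$.
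Otherwise we pass to an extension of degree $\Oh(\log n)$, which changes no rank and costs a polylogarithmic factor.
We use the Schwartz--Zippel lemma~\cite{Sch80}: a nonzero polynomial of degree $d$ vanishes at a uniformly random point with probability at most $d/|\F|$.

\subsubsection*{Clique-width and rank-width}

Let $A$ be a symmetric matrix indexed by $V$, over any field.
The \emph{cut-rank} of $X\subseteq V$ is $\rho_A(X)=\rk A[X,V\setminus X]$.
It does not depend on the diagonal of $A$.
A \emph{rank decomposition} is a rooted binary tree whose leaves are the elements of $V$.
We identify each node with the set of leaves below it.
The \emph{width} of the decomposition is the largest cut-rank of a node.
The \emph{rank-width} $rw(A)$ is the least $k\ge1$ such that some decomposition has width at most $k$~\cite{OS06,KR13}.
For a graph $G$, we write $rw_\F(G)$ for the rank-width of its adjacency matrix over $\F$.
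The usual rank-width is the case $\F=\F_2$.

A \emph{$k$-expression} builds a graph from single vertices with labels in $\{1,\dots,k\}$ by taking disjoint unions, renaming labels and joining two label classes.
The \emph{clique-width} $cw(G)$ is the least $k$ for which $G$ has a $k$-expression.

\begin{lemma}[\cite{OS06,Vat12}]\label{lem:widths}
Over every field, the rank-width of $G$ is at most $\min\{cw(G),tw(G)+1\}$, where $tw$ denotes treewidth.
Also, $rw_{\F_p}(G)\le rw_\Q(G)$ for every prime $p$.
\end{lemma}

Indeed, the cut defined by a subexpression has at most $k$ distinct rows.
The treewidth bound holds even if the rank of a cut is replaced by the size of a maximum matching across it~\cite{Vat12}.
Finally, reduction modulo $p$ cannot increase a rank.

\begin{lemma}[folklore]\label{lem:centroid}
If $rw(A)\le k$ and $Y\subseteq V$ has at least two elements, then some $S\subseteq V$ satisfies $\rho_A(S)\le k$ and $|Y|/3\le|S\cap Y|\le2|Y|/3$.
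\end{lemma}

\begin{proof}
Descend an optimal decomposition from the root, always moving to a child with the most elements of $Y$.
Stop at the first node that has at most $2|Y|/3$ of them.
\end{proof}

\subsubsection*{Hierarchical representations}

\begin{definition}\label{def:rep}
Let $B$ be a symmetric matrix indexed by $U\subseteq V$.
A \emph{$t$-representation} of $B$ consists of the diagonal of $B$, a rooted binary tree of height $\Oh(\log n)$ with leaf set $U$, and, for every internal node $W$ with children $X$ and $Y$, a factorization
$$B[X,Y]=L_WR_W\T$$
in which $L_W$ and $R_W$ have at most $t$ columns.
\end{definition}

\begin{lemma}\label{lem:rep}
Given a $t$-representation of $B$ and a set $S\subseteq U$, we can compute a $t$-representation of $B[S]$, and multiply $B[S]$ by a vector, in $\Ot(t\cdot|S|)$-time.
\end{lemma}

\begin{proof}
Each vertex stores its row of $L_W$ or $R_W$ for each of its $\Oh(\log n)$ ancestors $W$.
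To restrict to $S$, take the union of the paths from $S$ to the root, suppress the nodes with one child, and keep the rows stored in $S$.
To multiply, add up the contributions of the diagonal and of the blocks $L_WR_W\T$ and $R_WL_W\T$.
\end{proof}

\subsubsection*{Matrices given by products}

Let $B$ be a symmetric matrix indexed by $U$.
A \emph{product} is an evaluation of $z\mapsto Bz$.
By padding with zeros, one product also multiplies any submatrix of $B$ by a vector.
The \emph{first basis} of $B[X,Y]$ is the lexicographically first subset of $X$ whose rows form a basis of the row space.
For $P,Q\subseteq U$, not necessarily disjoint, the \emph{closure} of $P$ with respect to $Q$ is
$$\cl_B(P,Q)=\{u\in U\mid \rk B[P\cup\{u\},Q]=\rk B[P,Q]\}.$$
It contains $P$, and it can only shrink when $Q$ grows.

\begin{lemma}\label{lem:products}
The following can be done with error probability at most $n/|\F|$ per call.
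\begin{enumerate}
\item[(a)] If $\rk B[X,Y]\le t$, we can compute the first basis $I$ of $B[X,Y]$ and a factorization $B[X,Y]=L\cdot B[I,Y]$, with $2t$ products and $\Oh(t^2\cdot|U|)$ further time.
\item[(b)] If $|P|\le t$, then after $t$ products we can compute $\cl_B(P,Q)$, for any given $Q$, with one product and $\Oh(t^2\cdot|U|)$ further time.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $C=B[X,Y]$, and compute $C\Theta$ for a uniformly random matrix $\Theta$ with $t$ columns.
By the Schwartz--Zippel lemma, $\rk C\Theta=\rk C$ except with probability at most $\rk C/|\F|$.
In that case the rows of $C$ and of $C\Theta$ satisfy the same linear relations.
Gaussian elimination on $C\Theta$ gives $I$ and $L$.
Since $B$ is symmetric, $|I|$ more products give $B[I,Y]$.

(b) Compute $B[P,U]$ once.
Given $Q$, draw a uniform vector $z$ in the kernel of $B[P,Q]$ and compute $B[U,Q]z$.
Its coordinate $u$ is zero if $u\in\cl_B(P,Q)$, and it is uniform in $\F$ otherwise.
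\end{proof}

\section{Balanced cuts from a generic inverse}\label{sec:cuts}

In this section $A$ is a symmetric matrix over $\F$ indexed by $V$.
Let $D$ be the diagonal matrix of distinct indeterminates $x_v$, $v\in V$.
We work over the field $\mathbb K=\F(x_v\mid v\in V)$.
Every principal submatrix of $A+D$ is nonsingular, since its determinant contains the product of its indeterminates with coefficient $1$.
We call the symmetric matrix $M=(A+D)^{-1}$ the \emph{generic inverse} of $A$.
We recall Jacobi's identity: for $|P|=|Q|$,
\begin{equation}\label{eq:jacobi}
\det M[P,Q]=\pm\,\frac{\det\,(A+D)[V\setminus Q,V\setminus P]}{\det(A+D)}.
\end{equation}

\subsection{Closures have small cut-rank}

\begin{lemma}\label{lem:inverse}
Every principal submatrix of $M$ is nonsingular, and $\rho_M=\rho_A$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:jacobi}.
For the second, let $Y=V\setminus X$.
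The block $[X,Y]$ of the equation $(A+D)M=I$ reads
$(A+D)[X]\cdot M[X,Y]=-A[X,Y]\cdot M[Y]$.
Both principal submatrices here are nonsingular, so $\rk M[X,Y]=\rk A[X,Y]$.
\end{proof}

The next lemma is the reason for passing from $A$ to $M$.
It says that a closure, which is defined by looking only at the columns $Q$, has low rank against all the columns outside it.

\begin{lemma}\label{lem:closure}
Let $P,Q\subseteq U\subseteq V$ and let $X=\cl_{M[U]}(P,Q)$.
Then
$$\rk M[X,\,Q\cup(U\setminus X)]=\rk M[P,Q].$$
In particular, both $X$ and $X\setminus Q$ have cut-rank at most $\rk M[P,Q]$ in $M[U]$.
\end{lemma}

\begin{proof}
The matrices $M[X,Q]$ and $M[P,Q]$ have the same row space.
So it suffices to show that, for every $v\in U\setminus X$, the column $M[X,v]$ lies in the column space of $M[X,Q]$.

The row $M[v,Q]$ is not in that row space.
Hence some $z\in\mathbb K^Q$ satisfies $M[X,Q]z=0$ and $\lambda:=M[v,Q]z\ne0$.
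Let $\partial$ be the formal derivative with respect to $x_v$.
Differentiating $(A+D)M=I$ gives $\partial M=-M[V,v]\cdot M[v,V]$.
Differentiating $M[X,Q]z=0$ then gives
$$-\lambda\, M[X,v]+M[X,Q]\,\partial z=0 .$$
As $\lambda\neq0$, this expresses $M[X,v]$ as a combination of the columns of $M[X,Q]$.
\end{proof}

\subsection{A random chain of cuts}

For a set $Y$, the \emph{balance} of $X$ is $\bal_Y(X)=\min\{|Y\cap X|,|Y\setminus X|\}/|Y|$.

\begin{definition}\label{def:split}
Let $Y\subseteq U\subseteq V$ with $|Y|\ge2$, and let $t\ge 2$.
Write $U=\{q_1<\dots<q_N\}$ and $Q_b=\{q_1,\dots,q_b\}$.
The procedure $\textsc{Split}(U,Y,t)$ draws $p_1,\dots,p_{t-1}$ independently and uniformly from $Y$, and lets $P$ be the set of these vertices.
It considers the sets
$$X_b=\cl_{M[U]}(P,Q_b)\quad(0\le b<N),\qquad X_{N+b}=P\setminus Q_b\quad(0\le b\le N).$$
They form a chain $U=X_0\supseteq X_1\supseteq\dots\supseteq X_{2N}=\emptyset$.
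By binary search, it finds the least $b^*$ with $|X_{b^*}\cap Y|\le|Y|/2$.
It returns whichever of $X_{b^*-1}$ and $X_{b^*}$ has the larger balance.
\end{definition}

Note that $X_N=P=\cl_{M[U]}(P,Q_N)$, because $M[U]$ is nonsingular.
The procedure evaluates only $\Oh(\log n)$ closures, all for the same set $P$.

\begin{lemma}\label{lem:split}
The set $X$ returned by $\textsc{Split}(U,Y,t)$ always satisfies $\rho_{M[U]}(X)\le t-1$.
If $rw(A)\le k$, then
$$\mathbb E[\bal_Y(X)]\ \ge\ \begin{cases}1/36&\mbox{if } t=18k^2,\\ (2/9)^t/(2t)&\mbox{if } t=2k+1.\end{cases}$$
\end{lemma}

\begin{proof}
The bound on the cut-rank follows from Lemma~\ref{lem:closure} for the closures, and it is trivial for the subsets of $P$.
For the balance, we build a statistic of the sample that has large variance, but that rarely changes under resampling unless the chain contains a balanced set.

For $u\in U$, let $\tau_P(u)$ be the least $b$ with $u\notin X_b$.
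For any $P\subseteq U$, let
$$\pi(P)=\{q_b\mid \rk M[P,Q_b]>\rk M[P,Q_{b-1}]\}$$
be the set of pivot columns of $M[P,U]$.
The rows of $M[P,U]$ are independent by Lemma~\ref{lem:inverse}, so $M[P,\pi(P)]$ is square and nonsingular.
If $u\notin P$, then $\tau_P(u)\le N$, and adding the row $u$ raises the rank of $M[P,Q_b]$ exactly when $b\ge\tau_P(u)$.
One column raises a rank by at most one, so
\begin{equation}\label{eq:pivot}
\pi(P\cup\{u\})\ \mbox{ is the disjoint union of }\ \pi(P)\ \mbox{ and }\ \{q_{\tau_P(u)}\}.
\end{equation}

By Lemmas~\ref{lem:centroid} and~\ref{lem:inverse}, there is a set $S\subseteq V$ with $\rho_M(S)\le k$ and $\alpha:=|S\cap Y|/|Y|\in[1/3,2/3]$.
It is used only in the analysis.
The rows $P\cap S$ of $M[P,\pi(P)]$ are independent, and they have rank at most $k$ on the columns outside $S$.
Hence $|P\cap S|\le|\pi(P)\cap S|+k$.
The same argument on the columns gives $|\pi(P)\cap S|\le|P\cap S|+k$.
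For a sequence $\mathbf p$ of vertices with underlying set $P$, define
$$g(\mathbf p)=|\{i\mid p_i\in S\}|+|\pi(P)\cap S|-|P\cap S|.$$
Let $\Gamma=g(p_1,\dots,p_t)$ for $t$ independent uniform elements of $Y$.
We have shown that $\Gamma$ differs by at most $k$ from a binomial variable $\xi$ with parameters $t$ and $\alpha$.

\smallskip
\emph{Lower bound on the variance.}
If $t=18k^2$, the standard deviation of $\xi$ is at least $\sqrt{2t/9}=2k$, and that of $\Gamma-\xi$ is at most $k$.
So $\Var\Gamma\ge k^2$.
If $t=2k+1$, then $\Gamma\ge k+1$ when $\xi=t$, and $\Gamma\le k$ when $\xi=0$.
With an independent copy $\Gamma'$ of $\Gamma$, we get $\Var\Gamma=\frac12\mathbb E[(\Gamma-\Gamma')^2]\ge\alpha^t(1-\alpha)^t\ge(2/9)^t$.

\smallskip
\emph{Upper bound on the variance.}
Let $\mathbf p=(p_1,\dots,p_{t-1})$ be the sample drawn by \textsc{Split}, and let $u,u'$ be two more independent uniform elements of $Y$.
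The Efron--Stein inequality~\cite[Theorem~3.1]{BLM13} bounds the variance of a function of independent variables by half the sum, over the variables, of the expected squared change when that variable is redrawn.
Since $g$ is symmetric, it gives
$$\Var\Gamma\le\frac t2\cdot\mathbb E\big[(g(\mathbf p,u)-g(\mathbf p,u'))^2\big].$$
If $u\notin P$, then by~\eqref{eq:pivot} the increment $g(\mathbf p,u)-g(\mathbf p)$ is the indicator of $q_{\tau_P(u)}\in S$.
If $u\in P$, it is the indicator of $u\in S$, and $u=q_{\tau_P(u)-N}$.
In both cases the increment lies in $\{0,1\}$ and is determined by $\tau_P(u)$.
So the expectation above is at most $\Pr[\tau_P(u)\ne\tau_P(u')]$.

Now fix $\mathbf p$.
By the choice of $b^*$,
$$\Pr[\tau_P(u)>b^*]=\bal_Y(X_{b^*})\quad\mbox{and}\quad\Pr[\tau_P(u)<b^*]=\bal_Y(X_{b^*-1}).$$
Thus $\Pr[\tau_P(u)\ne b^*]\le2\bal_Y(X)$, and $\Pr[\tau_P(u)\ne\tau_P(u')]\le4\bal_Y(X)$.
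Averaging over $\mathbf p$ gives $\Var\Gamma\le2t\cdot\mathbb E[\bal_Y(X)]$.
Together with the lower bounds, this proves the lemma.
\end{proof}

A balance is at most $1/2$.
So if its expectation is at least $2\beta$, it is at least $\beta$ with probability at least $2\beta$.
To \emph{find a $\beta$-balanced cut} will mean to repeat \textsc{Split} up to $\Oh(\beta^{-1}\log n)$ times, until the balance is at least $\beta$.
If all attempts fail, the whole algorithm \emph{rejects}, that is, it reports that the rank-width is too large.
We use this with
\begin{equation}\label{eq:params}
(t,\beta)=\big(18(k+1)^2,\ 1/72\big)\qquad\mbox{or}\qquad(t,\beta)=\big(2k+1,\ (2/9)^{t}/(4t)\big).
\end{equation}
With high probability, the first choice does not reject a matrix of rank-width at most $k+1$, and the second does not reject a matrix of rank-width at most $k$.

\section{New parameterized algorithms for \textsc{Rank Decomposition}}\label{sec:main}

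\pb{Rank Decomposition}{A symmetric $n\times n$ matrix $A$ over $\F$, with $m$ nonzero entries above the diagonal, and an integer $k$ with $1\le k\le n$.}{A rank decomposition of $A$ whose width is bounded by a prescribed function of $k$, or the statement that $rw(A)>k$.}

We may assume that the diagonal of $A$ is zero and that $m\ge1$.
Call $\{u,v\}$ an \emph{edge} if $A[u,v]\ne0$.
List the edges as $e_1,\dots,e_m$ by nondecreasing larger endpoint.
Let $A_j$ be the symmetric matrix that keeps only the entries of $e_1,\dots,e_j$, and let $M_j$ be its generic inverse.
Thus $A_0=0$ and $A_m=A$.

\begin{lemma}\label{lem:prefix}
For every $j$ we have $rw(A_j)\le rw(A)+1$.
\end{lemma}

\begin{proof}
Let $j\ge1$ and let $v$ be the larger endpoint of $e_j$.
Setting to zero the rows and columns of $A$ from $v$ onwards increases no cut-rank.
The result differs from $A_j$ only in the row and the column of $v$, which changes each cut-rank by at most one.
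\end{proof}

\subsection{Replacing the indeterminates by random values}\label{sec:random}

We cannot afford to compute in $\mathbb K$.
Instead, we draw one uniformly random diagonal matrix $\widehat D$ over $\F$ and work with $\hM_j=(A_j+\widehat D)^{-1}$.
Some care is needed, because the submatrices we inspect are chosen adaptively.

A \emph{query} asks for a rank, a first basis or a closure in a submatrix of some $M_j$.
In the algorithms below, each query, as well as the final tree or the decision to reject, is determined by the input, the earlier answers and the vertices drawn by \textsc{Split}.
In the \emph{ideal run}, queries are answered exactly for the matrices $M_j$.
In the \emph{actual run}, they are answered for the matrices $\hM_j$ by means of Lemma~\ref{lem:products}.
The two runs use the same random bits for \textsc{Split}.

\begin{lemma}\label{lem:coupling}
Suppose that the ideal run makes $n^{\Oh(1)}$ queries.
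With high probability, all the matrices $\hM_j$ exist and every query of the ideal run has the same answer for $\hM_j$ as for $M_j$.
Moreover, whenever $\hM_j$ exists, $\rk\hM_j[P,Q]\le\rk M_j[P,Q]$ for all $P,Q$.
\end{lemma}

\begin{proof}
The last claim holds because a minor that vanishes identically also vanishes at $\widehat D$.
Now fix the random bits of \textsc{Split}.
This fixes the ideal run, independently of $\widehat D$.
Its answers are determined by the ranks of $n^{\Oh(1)}$ submatrices.
For each of them, choose a nonzero minor of largest order.
By~\eqref{eq:jacobi}, this minor is a nonzero polynomial of degree at most $n$ divided by $\det(A_j+D)$.
Except with probability $n^{\Oh(1)}/|\F|$, none of these polynomials and none of the $m+1$ determinants vanishes at $\widehat D$.
Then all these ranks are preserved.
\end{proof}

Whenever we call Lemma~\ref{lem:products}(a), we will have proved the required rank bound for $M_j$, so it also holds for $\hM_j$.
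In the event of Lemma~\ref{lem:coupling}, induction on the queries then shows that the two runs agree until some call to Lemma~\ref{lem:products} errs.
These calls use fresh randomness, so the runs agree to the end with high probability.
We may therefore bound widths and rejection probabilities in the ideal run, and bound the time of an actual run that agrees with it.
A run that exceeds the time bound is aborted.

\subsection{Computing the inverse by divide and conquer}

In this subsection $t=18(k+1)^2$.
We first show how to compress a principal submatrix of $\hM_j$ that is accessible only through products.

\begin{lemma}\label{lem:learn}
Let $U\subseteq V$.
With $\Ot(t)$ products with $\hM_j[U]$ and $\Ot(t^2\cdot|U|)$ further time, we can either compute a $t$-representation of $\hM_j[U]$ or reject.
If $rw(A)\le k$, then with high probability we do not reject.
\end{lemma}

\begin{proof}
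We grow the tree from the root $U$, one level per round.
At the start of a round, the current leaves form a partition $\cal W$ of $U$, and the factorizations of all current internal nodes are known.
These factorizations cover exactly the entries whose row and column lie in different parts of $\cal W$.
We can subtract their contribution from a product with $\hM_j[U]$ in $\Ot(t\cdot|U|)$-time.
What remains is a product with the block diagonal matrix whose blocks are $\hM_j[W]$, $W\in\cal W$.
So one product with $\hM_j[U]$ provides one product in every block, each on a vector of its own.

For all $W\in\cal W$ with $|W|\ge2$ in parallel, we find a $\frac1{72}$-balanced cut $X$ using $\textsc{Split}(W,W,t)$.
By Lemma~\ref{lem:split}, the block $[X,W\setminus X]$ has rank less than $t$.
We factor it by Lemma~\ref{lem:products}(a), and we make $X$ and $W\setminus X$ the children of $W$.
By Lemma~\ref{lem:products}, each $W$ needs $\Ot(t)$ products and $\Ot(t^2\cdot|W|)$ further time.
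So a round needs $\Ot(t)$ products with $\hM_j[U]$ and $\Ot(t^2\cdot|U|)$ further time.

After $\Oh(\log n)$ rounds all parts are singletons, and one more product gives the diagonal.
The claim on rejection follows from Lemmas~\ref{lem:split} and~\ref{lem:prefix}.
\end{proof}

Next we show where the products come from.
For $0\le i<j\le m$, let $S_{ij}$ be the set of endpoints of $e_{i+1},\dots,e_j$.
It has at most $2(j-i)$ elements.

\begin{lemma}\label{lem:update}
Let $S=S_{ij}\subseteq U\subseteq V$ and $E=(A_j-A_i)[S]$.
Then $I+\hM_i[S]E$ is nonsingular, and
\begin{align}
\hM_j[S]&=(I+\hM_i[S]E)^{-1}\,\hM_i[S],\label{eq:small}\\
\hM_j[U]&=\hM_i[U]-\hM_i[U,S]\,\big(E-E\,\hM_j[S]\,E\big)\,\hM_i[S,U].\label{eq:large}
\end{align}
\end{lemma}

\begin{proof}
Let $\Delta=A_j-A_i$, which is zero outside $S\times S$.
We have $\hM_i-\hM_j=\hM_i\Delta\hM_j=\hM_j\Delta\hM_i$.
Restricting the first equality to $S$ gives $(I+\hM_i[S]E)\,\hM_j[S]=\hM_i[S]$.
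Moreover,
$$\det(I+\hM_i[S]E)=\det(I+\hM_i\Delta)=\det(A_j+\widehat D)/\det(A_i+\widehat D)\ne0.$$
This proves~\eqref{eq:small}.
Combining the two equalities gives $\hM_j=\hM_i-\hM_i\Delta(\hM_i-\hM_j\Delta\hM_i)$, whose restriction to $U$ is~\eqref{eq:large}.
\end{proof}

Formula~\eqref{eq:large} uses the new inverse only on $S$.
It also requires no relation between the trees that represent $\hM_i[U]$ and $\hM_j[S]$.

\begin{proposition}\label{prop:inverse}
In $\Ot(k^4\cdot(n+m))$-time, we can either compute a $t$-representation of $\hM_m$ or reject.
If $rw(A)\le k$, then with high probability we do not reject.
\end{proposition}

\begin{proof}
We describe a recursive procedure $\textsc{Advance}(i,j,U)$, for $U\supseteq S_{ij}$.
It receives a $t$-representation of $\hM_i[U]$ and returns a $t$-representation of $\hM_j[U]$.
Let $S=S_{ij}$.
\begin{enumerate}
\item Restrict the given representation to $S$, by Lemma~\ref{lem:rep}.
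\item If $j=i+1$, compute the $2\times2$ matrix $\hM_j[S]$ by~\eqref{eq:small}.
Otherwise let $l=\lfloor(i+j)/2\rfloor$, call $\textsc{Advance}(i,l,S)$, and pass its output to $\textsc{Advance}(l,j,S)$.
In both cases we obtain a $t$-representation of $\hM_j[S]$.
\item Apply Lemma~\ref{lem:learn} to $\hM_j[U]$, evaluating each product by~\eqref{eq:large}.
\end{enumerate}
We call $\textsc{Advance}(0,m,V)$ on the diagonal matrix $\hM_0=\widehat D^{-1}$, represented on any balanced tree.
Correctness follows by induction from Lemmas~\ref{lem:learn} and~\ref{lem:update}.
Step~3 builds its output from scratch, so neither the ranks nor the heights accumulate along the recursion.

One product in Step~3 uses a constant number of products with $\hM_i[U]$, with $\hM_j[S]$ and with $E$.
The matrix $E$ has $2(j-i)$ nonzero entries, so this takes $\Ot(t\cdot|U|+j-i)$-time.
Hence a call costs $\Ot(t^2\cdot(|U|+j-i))$, apart from its recursive calls.
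For the first call, $|U|+j-i=n+m$.
For any other call, $|U|$ is at most twice the number of edges handled by its parent.
So $|U|+j-i$ sums to $\Oh(m)$ on each of the $\Oh(\log n)$ other levels of the recursion.
The total is $\Ot(t^2\cdot(n+m))$.
\end{proof}

\subsection{Controlling the width}

The tree of Proposition~\ref{prop:inverse} is already a rank decomposition of $A$ of width $\Oh(k^2\log n)$.
Indeed, the cut-rank of a node in $M_m$ is at most the sum of the ranks of the blocks at its ancestors.
We now use the representation to build a better tree.
Write $M=M_m$ and $\rho=\rho_A=\rho_M$.

A \emph{boundary} of $W\subseteq V$ is a set $Z\subseteq V\setminus W$ whose rows form a basis of the row space of $M[V\setminus W,W]$.
In particular $|Z|=\rho(W)$.

\begin{lemma}\label{lem:boundary}
Let $Z$ be a boundary of $W$ and let $U=W\cup Z$.
Let $X\subseteq U$ satisfy $\rho_{M[U]}(X)\le r$, and put $W_1=W\cap X$ and $W_2=W\setminus X$.
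Then the first basis of $M[U\setminus W_i,W_i]$ is a boundary of $W_i$, for $i=1,2$, and
$$\rho(W_1)\le r+|Z\cap X|,\qquad\rho(W_2)\le r+|Z\setminus X|.$$
\end{lemma}

\begin{proof}
Every row of $M[V\setminus W,W]$ is a combination of the rows $Z$, and this remains true on the columns $W_i$.
So $M[U\setminus W_i,W_i]$ and $M[V\setminus W_i,W_i]$ have the same row space.
The inequalities follow from $U\setminus W_1=(U\setminus X)\cup(Z\cap X)$ and $U\setminus W_2=X\cup(Z\setminus X)$.
\end{proof}

\subsubsection*{Main result}

\begin{theorem}\label{thm:main}
Let $A$ be a symmetric $n\times n$ matrix over a finite field, with $m$ nonzero entries above the diagonal, and let $k\ge1$.
Each of the following can be done by an algorithm that is correct with high probability.
\begin{enumerate}
\item[(a)] In $\Ot(k^4\cdot(n+m))$-time, compute a rank decomposition of $A$ of width $\Oh(k^2)$ and height $\Oh(\log n)$, or report that $rw(A)>k$.
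\item[(b)] In $\Ot(2^{\Oh(k)}\cdot n+m)$-time, compute a rank decomposition of $A$ of width at most $5k$, or report that $rw(A)>k$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $k\le n$.
For (b) we may even assume $k\le\log_2n$.
Otherwise we use the algorithm of Oum and Seymour~\cite{OS06}, which applies to every symmetric submodular function with value at most one on singletons.
It returns width $3k+1$ or rejects, in time $2^{\Oh(k)}n^{\Oh(1)}=2^{\Oh(k)}$.
Under these assumptions both algorithms make $n^{\Oh(1)}$ queries, so Section~\ref{sec:random} applies.

We start with Proposition~\ref{prop:inverse}, which in case (b) takes $\Ot(n+m)$-time.
Afterwards, a product with $\hM_m[U]$ takes $\Ot(k^2\cdot|U|)$-time for every $U$, by Lemma~\ref{lem:rep}.

We build the decomposition from the root down.
With each node $W$ we keep a boundary $Z$, starting from $W=V$ and $Z=\emptyset$.
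We maintain $|Z|\le w$, where $w$ is the target width.
If $|W|\le w$, we finish with any balanced tree on $W$, since all subsets of $W$ have cut-rank at most $w$.
Otherwise we choose a cut $X$ of $U=W\cup Z$ as explained below, and we give $W$ the children $W_1,W_2$ of Lemma~\ref{lem:boundary}.
Their boundaries are computed by Lemma~\ref{lem:products}(a), with rank bound $w$.
Note that $|U|\le2|W|$.

There are two kinds of steps.
A \emph{size step} divides $W$ with positive balance.
A \emph{rank step} ensures $\rho(W_i)<\rho(W)$, and hence $W_i\ne W$, for $i=1,2$.
In both cases the two children are nonempty.

\medskip\noindent
(a) Take the first pair $(t,\beta)$ of~\eqref{eq:params}, and $w=145t$.
\begin{itemize}
\item Suppose $|Z|\le144t$.
We do a size step: we find a $\frac1{72}$-balanced cut using $\textsc{Split}(U,W,t)$.
Then $|W_i|\le\frac{71}{72}|W|$, and $\rho(W_i)\le t+|Z|\le w$ by Lemma~\ref{lem:boundary}.
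\item Suppose $|Z|>144t$.
We do a rank step: we find a $\frac1{72}$-balanced cut using $\textsc{Split}(U,Z,t)$.
Then $\rho(W_i)\le t+\frac{71}{72}|Z|<|Z|-t\le144t$.
\end{itemize}
No two rank steps are consecutive, so the height is $\Oh(\log n)$.
A step takes $\Ot(t)$ products and $\Ot(t^2\cdot|W|)$ further time, which is $\Ot(k^4\cdot|W|)$ in all.
The nodes of one level are disjoint, so the construction takes $\Ot(k^4\cdot n)$-time.

\medskip\noindent
(b) Take the second pair $(t,\beta)$ of~\eqref{eq:params}, so that $\beta=2^{-\Oh(k)}$, and $w=5k$.
\begin{itemize}
\item Suppose $|Z|\le3k$.
We do a size step: we find a $\beta$-balanced cut using $\textsc{Split}(U,W,2k+1)$.
Then $|W_i|\le(1-\beta)|W|$ and $\rho(W_i)\le2k+|Z|\le w$.
\item Suppose $|Z|>3k$.
We do a rank step.
We compute $\hM_m[Z]$ with $|Z|$ products, and we search the at most $2^{5k}$ partitions $(Z_1,Z_2)$ of $Z$ for one with $\rk M[Z_1,Z_2]\le k$ and $|Z_1|,|Z_2|>k$.
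If there is none we reject, which is correct by Lemmas~\ref{lem:centroid} and~\ref{lem:inverse}.
Otherwise let $X=\cl_{M[U]}(Z_1,Z_2)\setminus Z_2$.
Then $X\cap Z=Z_1$, and $\rho_{M[U]}(X)\le k$ by Lemma~\ref{lem:closure}.
So $\rho(W_i)\le k+|Z_i|<|Z|$.
\end{itemize}
At most $2k$ rank steps are consecutive, so the height is $2^{\Oh(k)}\log n$.
A step takes $\Ot(2^{\Oh(k)}\cdot|W|)$-time, and the construction takes $\Ot(2^{\Oh(k)}\cdot n)$-time.

\medskip
In both cases, any tree output by the ideal run has width at most $w$.
If $rw(A)\le k$, then by Lemma~\ref{lem:split} and a union bound, with high probability no search for a balanced cut rejects.
\end{proof}

For the applications we need a representation of $A$ itself.

\begin{corollary}\label{cor:rep}
Let $k=rw(A)$.
Given only $A$, we can compute a $w$-representation of $A$ with $w=\Oh(k^2)$ in $\Ot(k^4\cdot(n+m))$-time, with high probability.
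The factors at each node $W$ have at most $\min\{w,|W|\}$ columns.
\end{corollary}

\begin{proof}
Run Theorem~\ref{thm:main}(a) with parameter $1,2,4,\dots$ until it returns a decomposition, and let $w=\Oh(k^2)$ be the bound on its width.
If $W$ has children $X,Y$, then $\rk A[X,Y]\le\rho_A(X)\le w$.
Each edge lies in exactly one such block, that of the lowest common ancestor of its ends.
We factor every block by Lemma~\ref{lem:products}(a), computing the products from the nonzero entries of that block.
This takes $\Ot(w\cdot m+w^2\cdot n)$-time.
\end{proof}

\section{Cycle and distance problems without a decomposition}\label{sec:graphs}

In this section $G=(V,E)$ is a graph with $n$ vertices, $m$ edges and adjacency matrix $A$.
All statements hold with high probability.
By Lemma~\ref{lem:widths}, each of them remains true with $k=cw(G)$.

\subsection{Problems considered}

The first problem is defined for every fixed graph $H$.
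\textsc{Triangle Counting} is the case $H=K_3$.

\pb{$H$-Counting}{A graph $G$.}{The numbers of subgraphs, and of induced subgraphs, of $G$ isomorphic to $H$.}

\pb{Girth}{A graph $G$.}{The length of a shortest cycle of $G$.}

\pb{Distance Oracle}{A graph $G$.}{A data structure that returns $dist_G(u,v)$ for any two vertices $u,v$.}

\subsection{Algorithms}

\begin{theorem}\label{thm:cycles}
For every graph $G$, \textsc{Triangle Counting} and \textsc{Girth} can be solved in $\Ot(k^4\cdot(n+m))$-time, where $k=rw_\Q(G)$.
\end{theorem}

\begin{proof}
Choose a prime $p$ with $n^3<p\le2n^3$, and apply Corollary~\ref{cor:rep} over $\F_p$.
By Lemma~\ref{lem:widths}, we obtain a $w$-representation of $A$ with $w=\Oh(k^2)$.

We count each triangle at the lowest node $W$ that contains it.
Let $X,Y$ be the children of $W$, and write $A[X,Y]=LR\T$.
Modulo $p$, twice the number of triangles with two vertices in $X$ and one in $Y$ is
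$$\tr\big(A[X]\cdot A[X,Y]\cdot A[Y,X]\big)=\tr\big((L\T A[X]L)\cdot(R\T R)\big).$$
By Lemma~\ref{lem:rep}, this can be computed in $\Ot(w^2\cdot|W|)$-time.
The triangles with two vertices in $Y$ are counted symmetrically.
The total is less than $p$, so we recover it exactly in $\Ot(w^2\cdot n)$-time.

\smallskip
For \textsc{Girth}, we may now assume that $G$ has no triangle.
For every internal node $W$, compute a maximal matching between its children $X$ and $Y$.
We claim that if its size $\mu$ exceeds $9w^2$, then $G$ has a cycle of length four.
Suppose that $G$ has none.
The matching selects a $\mu\times\mu$ submatrix of $A[X,Y]$ with ones on the diagonal and no $2\times2$ block of ones.
By the K\H{o}v\'ari--S\'os--Tur\'an bound~\cite{KST54}, it has at most $\mu^{3/2}+\mu$ ones, hence at most $\mu^{3/2}$ off the diagonal.
By Tur\'an's theorem, it contains an identity matrix of order at least $\mu/(2\sqrt\mu+1)\ge\sqrt\mu/3$.
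So $\sqrt\mu/3\le w$, which proves the claim.

If some matching is that large, we output $4$.
Otherwise, for each $W$, we run a breadth-first search in $G[W]$ from each of the $\Oh(w^2)$ vertices $r$ matched at $W$.
We record the minimum of $dist_{G[W]}(r,x)+1+dist_{G[W]}(r,y)$ over the non-tree edges $xy$.
This value is at least the girth, and at most the length of any cycle of $G[W]$ through $r$.
A shortest cycle of $G$ uses an edge between the children of the lowest node that contains it, so it passes through a vertex matched at that node.
Hence the least recorded value is the girth.
The searches take $\Oh(w^2\cdot(n+m))$-time per level of the tree.
\end{proof}

For larger patterns, we expand a $w$-representation into matrices of rank one.
For each column $\ell$ of $L_W$ and the corresponding column $r$ of $R_W$, both padded with zeros, we call $\ell r\T$ and $r\ell\T$ \emph{terms of $W$}.
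We write a term $c$ as $f_cg_c\T$.
If $u$ and $v$ lie in different children of $W$, in either order, then
\begin{equation}\label{eq:terms}
A[u,v]=\sum_{c\ \mathrm{term\ of}\ W}f_c(u)\,g_c(v).
\end{equation}

\begin{theorem}\label{thm:patterns}
For every fixed $H$ and every graph $G$, \textsc{$H$-Counting} can be solved in time $\Ot(k^4\cdot(n+m))+(k\log n)^{\Oh(1)}\cdot n$, where $k=rw_\Q(G)$ and the exponent depends only on $H$.
\end{theorem}

\begin{proof}
Let $h=|V(H)|$.
It suffices to count injective homomorphisms.
Dividing by the number of automorphisms gives the number of subgraphs, and inclusion--exclusion over the supergraphs of $H$ on $V(H)$ gives the number of induced subgraphs.
We apply Corollary~\ref{cor:rep} modulo a prime $p$ with $n^h<p\le2n^h$.

Orient the edges of $H$ arbitrarily.
Consider a node $W$, a set $S\subseteq V(H)$, and a map $\sigma$ that assigns a term of a proper ancestor of $W$ to each arc with exactly one end in $S$.
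Summing over the injections $\varphi:S\to W$, and letting $ab$ range over the arcs of $H$, define
$$N(W,S,\sigma)=\sum_{\varphi}\ \prod_{a,b\in S}A[\varphi(a),\varphi(b)]\prod_{a\in S,\,b\notin S}f_{\sigma(ab)}(\varphi(a))\prod_{a\notin S,\,b\in S}g_{\sigma(ab)}(\varphi(b)).$$
The required number is $N(V,V(H),\emptyset)$.
At a leaf, the sum has at most one summand.

Let $W$ have children $W_1,W_2$.
We group the injections by the partition $(S_1,S_2)$ of $S$ with $S_i=\varphi^{-1}(W_i)$, and we expand each arc between $S_1$ and $S_2$ by~\eqref{eq:terms}.
This gives
$$N(W,S,\sigma)=\sum_{(S_1,S_2)}\ \sum_{\sigma'}N(W_1,S_1,\sigma_1)\cdot N(W_2,S_2,\sigma_2).$$
Here $\sigma'$ assigns terms of $W$ to the arcs between $S_1$ and $S_2$, and $\sigma_i$ is the restriction of $\sigma\cup\sigma'$ to the arcs with exactly one end in $S_i$.
A node and its ancestors have $\Oh(w\log n)$ terms.
So each node takes $\Oh((w\log n)^{|E(H)|})$-time.
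\end{proof}

Distance labels that are polynomial in the clique-width can be built from a given expression~\cite{CV03,Duc22}.
They record distances to the neighbourhood classes of each cut.
A cut of rank $w$ may have $2^w$ classes, so we record a chain of subspaces instead.

\begin{theorem}\label{thm:oracle}
For every graph $G$ and finite field $\F$, a \textsc{Distance Oracle} with query time $\Ot(k^6)$ can be built in $\Ot(k^6\cdot(n+m))$-time, where $k=rw_\F(G)$.
\end{theorem}

\begin{proof}
Apply Corollary~\ref{cor:rep}.
Let $W$ be a node with children $X,Y$.
Let $\ell_x$ and $r_y$, for $x\in X$ and $y\in Y$, be the rows of $L_W$ and $R_W$.
Then $xy\in E$ if and only if $\langle\ell_x,r_y\rangle\ne0$.
For $u\in W$ and $d\ge0$, put
$${\cal L}_d(u)=\mathrm{span}\{\ell_x\mid dist_{G[W]}(u,x)\le d\},\qquad{\cal R}_d(u)=\mathrm{span}\{r_y\mid dist_{G[W]}(u,y)\le d\}.$$
For each $u$ we store at most $w$ independent vectors, each with a date, such that those of date at most $d$ form a basis of ${\cal L}_d(u)$.
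We store a second list for the spaces ${\cal R}_d(u)$.

The space ${\cal L}_{d+1}(u)$ is the sum of the spaces ${\cal L}_d(u')$ over $u'=u$ and the neighbours $u'$ of $u$ in $G[W]$.
So the lists can be computed by a breadth-first propagation.
At date $0$, offer $\ell_x$ to each $x\in X$.
A vertex accepts an offered vector if it is independent of its list.
A vector accepted at date $d$ is offered to all neighbours in $G[W]$ at date $d+1$.
Each edge carries at most $2w$ offers, and each test takes $\Oh(w^2)$-time.
Over all levels, this takes $\Ot(w^3\cdot(n+m))$-time.

By bilinearity, ${\cal L}_a(u)$ and ${\cal R}_b(v)$ fail to be orthogonal exactly when some edge $xy$, with $x\in X$ and $y\in Y$, satisfies $dist_{G[W]}(u,x)\le a$ and $dist_{G[W]}(v,y)\le b$.
Consider the pairs formed by a vector of date $a$ in the first list of $u$ and a vector of date $b$ in the second list of $v$, with nonzero inner product.
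The least value of $a+1+b$ is the length of a shortest $uv$-walk in $G[W]$ that traverses an edge from $X$ to $Y$.
It is found in $\Oh(w^3)$-time.

For $u\ne v$, we return the minimum of these values over the common ancestors $W$ and over both orders of $u,v$.
This is correct because a shortest $uv$-path uses an edge between the children of the lowest node that contains it.
\end{proof}

\section{Applications to matrices}\label{sec:matrices}

Fast solvers for hierarchical matrices take the hierarchy as given, and it usually comes from an underlying geometry~\cite{Hac99,LLY11}.
Over a finite field, Theorem~\ref{thm:main} finds a suitable hierarchy whenever one exists, in whatever order the rows and columns are listed.

For an arbitrary matrix $C$, let $A_C=\left(\begin{smallmatrix}0&C\\C\T&0\end{smallmatrix}\right)$.
If $C$ is symmetric, then $rw(A_C)\le2\,rw(C)$, as one sees by making the two copies of each index siblings.
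So the next theorem covers the adjacency and Laplacian matrices of graphs of clique-width $k$.
We reduce to the following result.

\begin{lemma}[\cite{FLPSW18}]\label{lem:gauss}
Let $K$ be a matrix with $N$ rows and columns in total.
Suppose we are given a path decomposition of width $b$ of the bipartite graph of its nonzero entries.
Then its rank, its determinant if it is square, and a solution of a given system $Kz=y$ if one exists, can be computed in $\Oh(b^2\cdot N)$-time.
\end{lemma}

\begin{theorem}\label{thm:linear}
Let $C$ be a matrix over a finite field, with $n$ rows and columns in total and $m$ nonzero entries, and let $k=rw(A_C)$.
With high probability, its rank, its determinant if it is square, and a solution of a given system $Cx=y$ if one exists, can be computed in $\Ot(k^4\cdot(n+m))$-time.
\end{theorem}

\begin{proof}
Apply Corollary~\ref{cor:rep} to $A_C$, which has a zero diagonal and is therefore the sum of its terms.
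The factors have entries in the original field even if we computed in an extension, because the matrix $L$ of Lemma~\ref{lem:products}(a) is unique.
Restricting each $f_c$ to the rows of $C$ and each $g_c$ to its columns gives $C=\Phi\Psi\T$, where $\Phi$ and $\Psi$ have one column per term.
A node $W$ has at most $2\min\{w,|W|\}$ terms, so the number $s$ of terms is $\Ot(n)$.
Let
$$K=\begin{pmatrix}0&-\Phi\\ \Psi\T&I_s\end{pmatrix}.$$
The Schur complement of $I_s$ in $K$ is $C$.
Hence $\rk K=\rk C+s$, and $\det K=\det C$ when $C$ is square.
Also, $Cx=y$ if and only if $K\binom{x}{x'}=\binom{y}{0}$ for some $x'$.

Go through the leaves $v$ of the tree from left to right.
For each of them form a bag containing $v$, together with the row and the column of every term of an ancestor of $v$.
Each term occurs in consecutive bags.
The terms of $W$ are supported in $W$, so every nonzero entry of $K$ is covered by a bag.
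This is a path decomposition of width $\Ot(k^2)$, and Lemma~\ref{lem:gauss} applies.
\end{proof}

Three questions about Theorem~\ref{thm:main}(a) remain.
We do not know whether it can be derandomized, whether its logarithmic factors can be removed, or whether its running time can be lowered to $\Ot(k^{\Oh(1)}\cdot n+m)$.

\end{document}
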